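\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\d{\partial}
\def\f{\frac}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\m{\mathfrak{m}}
\def\T{\mathcal{T}}
\def\res{\operatorname{res}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}
\title{Completeness of Miura invariants and integrable deformations of semi-Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Miura invariants of Arsie and Lorenzoni determine an integrable system up to Miura transformations, for any number of components and to all orders in $\epsilon$, provided that each of them depends on the wave number. We classify these systems by explicit free functional parameters. In particular, every semi-Hamiltonian system with $n$ components locally admits integrable dispersive deformations, parameterized by $n$ sequences of functions of one variable. For $n=1$ this gives the Arsie--Lorenzoni--Moro conjectures on viscous and on dispersive conservation laws. The hypothesis on the invariants cannot be removed: we construct a non-trivial tau-symmetric Hamiltonian deformation of $u_t=uu_x$ which starts at order $\epsilon^{18}$ and has trivial Miura invariant. This disproves the zero-dispersion part of the Hodge universality conjecture of Dubrovin, Liu, Yang and Zhang.
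\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the classification of systems
\beq\label{sys}
u^i_t=A^i_j(u)u^j_x+\epsilon\big(B^i_j(u)u^j_{xx}+B^i_{jk}(u)u^j_xu^k_x\big)+\epsilon^2\big(C^i_j(u)u^j_{xxx}+\dots\big)+\dots,
\eeq
$i=1,\dots,n$, up to Miura transformations
\beq\label{Miura}
u^i\mapsto u^i+\sum_{k\ge1}\epsilon^kF^i_k(u,u_x,\dots),\qquad \deg F^i_k=k.
\eeq
The series in $\epsilon$ are formal. All coefficients are holomorphic on a product of discs $U=U_1\times\dots\times U_n$ containing the origin. We call \eqref{sys} integrable when the following two conditions hold.
\begin{enumerate}
\item The dispersionless limit is semi-Hamiltonian \cite{Ts}, with the $u^i$ as Riemann invariants. Thus it reads $u^i_t=v^iu^i_x$ (there is no summation convention from now on), where $v^i\not\equiv v^j$ for $i\ne j$ and $v$ solves a linear system
\beq\label{tsarev}
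\d_jw^i=a_{ij}(w^j-w^i),\qquad i\ne j,
\eeq
whose coefficients are holomorphic on $U$ and satisfy the compatibility conditions
\beq\label{darboux}
\d_ka_{ij}=a_{ij}a_{jk}+a_{ik}a_{kj}-a_{ij}a_{ik},\qquad i,j,k\ \text{distinct}.
\eeq
The commuting flows $X^0_w=(w^iu^i_x)$, with $w$ a solution of \eqref{tsarev}, form a \emph{semi-Hamiltonian hierarchy}.
\item The system is the member $X_v$ of a family of commuting flows $X_w=X^0_w+O(\epsilon)$, indexed by all solutions of \eqref{tsarev}. Such a family is an \emph{integrable deformation} of the hierarchy.
\end{enumerate}
In \cite{AL} the $X_w$ are only required to commute with $X_v$. The two definitions agree when $\d_iv^i\not\equiv0$ for all $i$, by Lemma \ref{centr} below.

Arsie and Lorenzoni \cite{AL} proved that the eigenvalues $\lambda_i(u,p)=v^i+O(p)$ of the \emph{Miura matrix} $A+Bp+Cp^2+\dots$ are unchanged by \eqref{Miura}, and named them \emph{Miura invariants}. For $n=1$ it had been conjectured in \cite{ALM2} that integrable equations with equal invariants are Miura equivalent, and \cite{AL} suggests the same for systems. The results known to us are the following.
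\begin{itemize}
\item Semisimple bi-Hamiltonian structures are classified to all orders by their central invariants \cite{DLZ,CPS}.
\item In the scalar case, computations at low order indicate two functional parameters for viscous equations \cite{LZ}, one for viscous conservation laws \cite{ALM1}, and infinitely many for dispersive conservation laws \cite{ALM2}. For a precise form of the last statement see \cite[Conjecture 2.8]{BXY}. Constant values of the parameters were realized in \cite{BR}, and linear ones in \cite{BXY}.
\item Hern\'andez Iglesias \cite{HI} proved uniqueness to all orders for scalar tau-symmetric Hamiltonian hierarchies with non-zero dispersion, where the parameters are constants. With \cite{BR}, this settles the generic part of the Hodge universality conjecture \cite{DLYZ}. The case of zero dispersion is deferred there to a separate paper.
\item For the two-component hierarchies of $B_2$ and $I_2(m)$, deformations were classified up to $\epsilon^2$ in \cite{AL}. Semisimple flat $F$-manifolds have dispersive deformations to all orders, of double ramification type \cite{ABLR}. Further families for Frobenius manifolds appear in \cite{LRYZ}.
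\end{itemize}

Our first result is the converse of the invariance theorem of \cite{AL}.

\begin{theorem}\label{thmA}
Consider two integrable systems with the same dispersionless limit, and assume that no Miura invariant of the first is independent of $p$. They are related by a Miura transformation, holomorphic on $U$, if and only if their Miura invariants coincide.
\end{theorem}

We also determine which invariants occur. A solution of \eqref{tsarev} is specified by its \emph{axis data} $f_i(u^i)$, the restrictions of $w^i$ to the $i$-th coordinate axis. Let $w_{i,k}$ be the solution with $f_i=(u^i)^k/k!$ and $f_j=0$ for $j\ne i$, and put $X_{i,k}=X_{w_{i,k}}$. On the $i$-th axis, write the $i$-th Miura invariant of $X_{i,1}$ as
\beq\label{cik}
u^i+\sum_{k\ge1}c_{i,k}(u^i)p^k .
\eeq
The deformation is \emph{non-degenerate} if for each $i$ some $c_{i,k}(0)$ is non-zero. We then denote the least such $k$ by $m_i$.

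\begin{table}[h]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
{\bf Type of the index $l$}&{\bf Miura data}&{\bf Dispersionless data} ($i\ne l$)\\
\hline
Viscous, $m_l=1$&$c_{l,1},\ c_{l,2}$&$a_{il}$ on the $u^i$-axis\\
\hline
Dispersive, $m_l=2$&$c_{l,2},\ c_{l,4},\ c_{l,6},\dots$&$a_{il}$ on the $(u^i,u^l)$-plane\\
\hline
\end{tabular}
\end{center}
\caption{\footnotesize The free data of a non-degenerate integrable deformation.}\label{tab}
\end{table}

\begin{theorem}\label{thmB}
\begin{enumerate}
\item[(a)] In a non-degenerate integrable deformation each $m_i$ is $1$ or $2$.
\item[(b)] The $m_i$ and the data of Table \ref{tab} determine the dispersionless hierarchy, and they determine the deformation up to a Miura transformation.
\item[(c)] Any $m_i\in\{1,2\}$ and any data with $c_{i,m_i}(0)\ne0$ are realized in a neighbourhood of the origin.
\item[(d)] Near the origin, the deformations with $m_1=\dots=m_n=2$ of any given semi-Hamiltonian hierarchy are classified by arbitrary functions $c_{i,2g}(u^i)$, $g\ge1$, with $c_{i,2}(0)\ne0$. Each class has a representative even in $\epsilon$, to which all hydrodynamic conserved densities extend.
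\end{enumerate}
\end{theorem}

Finally, completeness can fail as soon as one invariant does not depend on $p$, even among systems of conservation laws.

\begin{theorem}\label{thmC}
\begin{enumerate}
\item[(a)] There are local functionals $H_k=\int\big(\f{u^{k+2}}{(k+2)!}+O(\epsilon^{18})\big)dx$, $k\ge0$, with differential polynomial densities, which commute for the Poisson operator $\d_x$ and satisfy
\[
H_0=\int\f{u^2}2dx,\quad H_1=\int\Big(\f{u^3}6+\epsilon^{18}u_{xx}^9+O(\epsilon^{36})\Big)dx,\quad \f{\d H_{k+1}}{\d u}=H_k.
\]
The flow of $H_1$ has Miura invariant $\lambda=u$, but it is not Miura equivalent to $u_t=uu_x$.
\item[(b)] Take any semi-Hamiltonian hierarchy and any non-empty $I\subset\{1,\dots,n\}$. Near the origin there are two inequivalent integrable deformations with the same Miura invariants, such that $\lambda_i$ is independent of $p$ for $i\in I$ and $c_{i,2}=1$ for $i\notin I$. All hydrodynamic conserved densities extend to both.
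\end{enumerate}
\end{theorem}

The uniqueness proof uses the symbolic method, in particular the coprimality argument of Sanders and Wang \cite{SW}. Its closest antecedent is \cite{HI}. There too the problem is linearized at KdV by a weight filtration, and a resonance leads to a first order differential equation. The existence proof uses reciprocal transformations involving all the times. Related transformations occur in \cite{BT}, in the deformations of \cite{LRYZ} and in the generalized $T\bar T$ deformations of \cite{SZ}. At the dispersionless level our construction is a form of Zakharov's dressing \cite{Za}. The counterexample is built from quasi-Miura transformations \cite{DZ,LZ}.

Section \ref{sec2} collects the tools and proves Theorem \ref{thmB}(a). Section \ref{sec3} solves the linearized problem, and Section \ref{sec4} deduces Theorems \ref{thmB}(b) and \ref{thmA}. Existence is proved in Section \ref{sec5} and Theorem \ref{thmC} in Section \ref{sec6}.

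\section{Integrable deformations and dispersion relations}\label{sec2}

Write $u^i_k=\d_x^ku^i$ and $\deg u^i_k=k$. The degree determines the power of $\epsilon$, so we set $\epsilon=1$. Let $\A$ be the algebra of differential polynomials, completed by degree, and $\m$ the ideal of elements with no term of degree zero. The Miura matrix of a vector field $X\in\m^n$ records $X$ modulo $\m^2$. We put
\[
D_X=\sum_{i,k}(\d_x^kX^i)\f{\d}{\d u^i_k},\qquad [X,Y]=D_YX-D_XY .
\]
The map $\pi_i$ sets $u^j$ and all its derivatives to zero for every $j\ne i$.

\subsection{The dispersionless hierarchy}

\begin{lemma}\label{goursat}
Let $b_{ij}$ be holomorphic on $U$. A formal solution at the origin of $\d_jy^i=a_{ij}(y^j-y^i)+b_{ij}$, $i\ne j$, is determined by its axis data. If these are holomorphic on the $U_i$, it is holomorphic on $U$ and depends continuously on them.
\end{lemma}
\begin{proof}
Integrate $dy^i$ along the segment joining $u$ to its projection on the $i$-th axis. The resulting integral equation has a unique formal solution. On a product of compact subdiscs containing $0$ it is a contraction for the norm $\sup e^{-M\sum|u^j|}|y|$ with $M$ large.
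\end{proof}

For $b_{ij}=0$ all axis data occur, by \eqref{darboux} (see \cite{Ts}), and any point can serve as origin. Hence the span of the $w_{i,k}$ is dense in the space of solutions, and its elements realize arbitrary values of $(w^i,\d_iw^i)$ at any given point.

\begin{lemma}\label{centr}
If $v^i\not\equiv v^j$ and $\d_iv^i\not\equiv0$, a field $Y$ of degree $d\ge2$ commuting with $X^0_v$ is zero. A density of positive degree conserved by $u_t=uu_x$ is a total derivative.
\end{lemma}
\begin{proof}
The scalar case is in \cite{LZ}. In general, with $\nabla_i=D_{X^0_v}-v^i\d_x$, we have $\nabla_iY^i=u^i_1\sum_j\d_jv^i\,Y^j$. Let $N$ be the highest order of a derivative in $Y$. The coefficient of $u^j_{N+1}$ shows that $Y^i$ contains no $u^j_N$ with $j\ne i$. If $N=1$, then $Y^i=y^i(u)(u^i_1)^d$, and the coefficient of $(u^i_1)^{d+1}$ gives $(d-1)y^i\d_iv^i=0$.

If $N\ge2$, some $g=\d Y^i/\d u^i_N$ is a non-zero solution of
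\[
\nabla_ig+(\alpha\,\d_xv^i+\beta\,u^i_1\d_iv^i)\,g=0
\]
with $(\alpha,\beta)=(N,0)$. A solution of order $M\ge1$ contains no $u^j_M$ with $j\ne i$. If $M\ge2$, then $\d g/\d u^i_M$ solves the equation with $(\alpha+M,\beta+1)$. So we reach a non-zero solution $y(u)(u^i_1)^e$ with $\alpha>0$ and $\beta,e\ge0$. The coefficient of $(u^i_1)^{e+1}$ gives $(e+\alpha+\beta)y\,\d_iv^i=0$, a contradiction.

For the last claim, $\d_x\f{\delta\rho}{\delta u}$ commutes with $uu_x$ whenever $\rho$ is conserved.
\end{proof}

Let $L=\sum_{k\ge1}\d_x^k(uu_1)|_{u=0}\,\d/\d u_k$, acting on $\C[u_1^{\pm1},u_2,\dots]$. If a monomial $Z$ has degree $e$ and $\nu$ factors different from $u_1$, then $LZ=(e+\nu)u_1Z$ plus terms with a lower power of $u_1$ (compare \cite{LZ,DLYZ}). Therefore
\beq\label{Linj}
L\ \text{is injective in degrees}\ge1,\qquad L-u_1\ \text{is injective in degrees}\ge2 .
\eeq

\begin{lemma}\label{alg}
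Let $w_1,\dots,w_{2n}$ be solutions of \eqref{tsarev} whose vectors $(w^i,\d_iw^i)$ are independent on an open set. Define functions $\phi_{l\alpha}$ there by $\sum_\alpha\phi_{l\alpha}w_\alpha=0$ and $\sum_\alpha\phi_{l\alpha}\d_iw^i_\alpha=\delta_{il}$. On fields of degree $d\ge2$ the map
\[
Y\mapsto\Big(\sum_\alpha\phi_{l\alpha}[X^0_{w_\alpha},Y]\Big)_{l=1,\dots,n}
\]
is linear over functions of $u$ and injective at each point.
\end{lemma}
\begin{proof}
At a point $u_*$ the $l$-th entry is $[X^0_w,Y]$, where $w(u_*)=0$ and $\d_jw^i(u_*)=\delta_{ij}\delta_{il}$. Derivatives of the coefficients of $Y$ are multiplied by components of $w$, so they drop out. What remains of the $i$-th component is $(\delta_{il}u^i_1-L^{(l)})Y^i$, where $L^{(l)}$ is $L$ in the jets of $u^l$, plus terms that raise the number of factors by at least two. Suppose all entries vanish, and consider the part of $Y(u_*)$ with fewest factors. By \eqref{Linj}, its $i$-th component involves only the jets of $u^i$, and then it is zero.
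\end{proof}

Thus a field with no terms of degree less than $2$ which commutes with all the $X_{i,k}$ is zero. In particular $X_w$ is linear in $w$ and $X_{(1,\dots,1)}=u_x$. By induction on the degree, each homogeneous part of $X_w$ is a linear differential expression in $w$. Hence an integrable deformation can be restricted to smaller discs.

\subsection{Symbols and dispersion relations}

The Miura matrices of the $X_w$ commute, and at each point some $w$ has distinct components. So there is a unique matrix $1+O(p)$ with unit diagonal, holomorphic on $U$, which diagonalizes all of them. By \cite{AL}, a Miura transformation conjugates the Miura matrices by the symbol of its quasilinear part. From now on we therefore assume that \emph{all Miura matrices are diagonal}, and we denote their entries by $\omega^i_w(u,p)/p$.

Expand a field $Y$ at a point $u_*$ in the variables $u^i-u^i_*,u^i_1,u^i_2,\dots$. The \emph{length} of a monomial is its number of factors. The part $Y^{(N)}$ of length $N$ is identified with its \emph{symbol} $Y^i_{j_1\dots j_N}(p_1,\dots,p_N)$. This is the coefficient of $z_1\cdots z_Ne^{Px}$, where $P=\sum p_a$, in $Y^i$ evaluated at $u^j=u^j_*+\sum_a\delta^j_{j_a}z_ae^{p_ax}$. For example, $uu_x$ has quadratic symbol $p_1+p_2$. We use three elementary rules.
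\begin{itemize}
\item Setting $p_N=0$ gives the symbol of $\d Y/\d u^{j_N}$.
\item The symbol of $D_YX$ is a sum over subsets of the arguments. The subset is fed to $Y$, and its sum becomes one argument of $X$.
\item The bracket with the linear part of $X_w$ multiplies a symbol by $\Omega_w=\omega^i_w(P)-\sum_a\omega_w^{j_a}(p_a)$.
\end{itemize}
Let $B_w$ and $T_w$ be the quadratic and cubic symbols of $X_w$. Commutativity gives, in every component,
\begin{gather}
\Omega_wB_{w'}=\Omega_{w'}B_w,\label{quad}\\
\Omega_wT_{w'}+\sum_{\rm cyc}B_w(p_1+p_2,p_3)B_{w'}(p_1,p_2)=(w\leftrightarrow w'),\label{cub}
\end{gather}
where the product includes a sum over the intermediate index.

Differentiate the component $B^i_{ii}$ of \eqref{quad} in $p_2$ at $p_2=0$. Near any point we can choose $w'$ with $\d_iw'^i\ne0$. We obtain a power series $\mu_i(u,p)$ in $p$, holomorphic on $U$ and independent of $w$, such that
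\beq\label{transport}
\d_p\omega^i_w-w^i=\mu_i\,\d_i\omega^i_w .
\eeq
On the $i$-th axis, \eqref{cik} determines $\mu_i$. Equation \eqref{transport} then determines $\omega^i_w$ on that axis from $f_i$, recursively in powers of $p$.

Let $m=m_i$ and $c=c_{i,m}(0)$, and give $u^i$ and $p$ the weights $m$ and $1$. On the axis, $\mu_i=(m+1)cp^{m-1}$ plus terms of higher weight. Hence
\beq\label{lin}
\omega^j_{i,k}(0,p)=\delta_{ij}\big(\gamma_kc^kp^{km+1}+O(p^{km+2})\big),\qquad \gamma_0=1,\quad\gamma_k=\f{m+1}{km+1}\,\gamma_{k-1}.
\eeq

\begin{proof}[Proof of Theorem \ref{thmB}(a)]
We work at the origin and label $X_{i,k}$ by $k$. The order of a symbol is its lowest total degree, which is at least one. Let $j\ne i$. For the components $B^j_{ii}$ and $B^i_{ji}$ the factor $\Omega_0$ has order one. By \eqref{quad}, these components of $B_k$ have order at least $km+1$. For the component $B^i_{ii}$ we have $B_1=p_1+p_2+\dots$, so \eqref{quad} gives $B_2=c(p_1+p_2)\phi+\dots$, with
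\[
\phi(p_1,p_2)=\f{m+1}{2m+1}\cdot\f{(p_1+p_2)^{2m+1}-p_1^{2m+1}-p_2^{2m+1}}{(p_1+p_2)^{m+1}-p_1^{m+1}-p_2^{m+1}} .
\]
In particular $(p_1+p_2)\phi$ is a polynomial, of degree $m+1$. Also $(T_2)^i_{iii}=P+\dots$. The terms of order $m+2$ in \eqref{cub} for the pair $(1,2)$, divided by $cP$, give
\[
P^{m+1}-\sum_ap_a^{m+1}+\sum_{\rm cyc}(p_1+p_2)\big[\phi(p_1,p_2)-\phi(p_1+p_2,p_3)\big]=0 .
\]
Suppose $m\ge3$. Then $\phi(q,t)=q^m+\f m2q^{m-1}t+\tau q^{m-2}t^2+O(t^3)$ with $\tau=m(3m-2)/12$. At $p_3=1$, the coefficient of $p_1^2p_2$ on the left is
\[
\f{(m+1)m(m-1)}2-3\tau-\f m2\binom m2-(m-1)\tau=-\f{m(m+2)}{12}\ne0,
\]
a contradiction.
\end{proof}

\section{Infinitesimal deformations of Burgers and KdV}\label{sec3}

Let $K_k=\f{u^k}{k!}u_x+\dots$ be the Burgers hierarchy ($m=1$) or the KdV hierarchy ($m=2$), with $K_1=uu_x+cu_{m+1}$. The $K_k$ are polynomials and total derivatives. Give $u_k$ the weight $m+k$, and say that a field $Y$ has weight $s$ if $D_Y$ raises weights by $s$. Then $K_k$ has weight $km+1$. The field $\d_uK_k-K_{k-1}$ commutes with $K_1$, so Lemma \ref{centr} gives the Galilean relation $\d_uK_k=K_{k-1}$.

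A \emph{cocycle of weight $s$} is a family of polynomial fields $C_k$, of weight $km+1+s$, with $[K_j,C_k]=[K_k,C_j]$. Equivalently, the fields $K_k+\delta C_k$ commute over $\C[\delta]/(\delta^2)$. It is \emph{trivial} if $C_k=[K_k,Y]$ for a polynomial field $Y$, which can be taken of weight $s$.

\subsection{An identity for three waves}

Consider a scalar integrable deformation which is non-degenerate at $u_*$, or a family $K_k+\delta C_k$ in which $C$ has no terms of degree less than $2$. Take symbols at $u_*$ of the flows $X_f$ and $X_g$, where $f=u-u_*$ and $g=(u-u_*)^3/6$. By \eqref{quad}, $B_w=\Omega_wS$ with $S=B_f/\Omega_f$. Put $\kappa=1/\mu$ and
\begin{gather*}
E_w(p)=\omega_w(p)+\omega_w(-p),\qquad b_w(p)=B_w(p,-p),\\
\T_w(p,q)=T_w(p,-p,q)+\sum_\pm B_w(q,\pm p)\,S(q\pm p,\mp p).
\end{gather*}
In the next lemma a prime denotes the derivative in the wave number.

\begin{lemma}\label{three}
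We have
\begin{gather}
E_f\T_g-E_g\T_f=b_g\,\d_u\omega_f(q)-b_f\,\d_u\omega_g(q),\label{star}\\
\T_g(0,q)=(\d_u\kappa-\kappa\kappa')(q)\;\omega_g'(q).\label{T0}
\end{gather}
If $m=1$, then with $\chi(u)=\lim_{p\to0}b_f/E_f$ we have
\beq\label{visc}
\d_p\mu=\mu\,\d_u\mu-\chi\mu^2 .
\eeq
\end{lemma}
\begin{proof}
Evaluate \eqref{cub} at $(p,-p,q)$, where $\Omega_w=-E_w$. The pair $(p,-p)$ produces the right side of \eqref{star}. For the pairs $(q,\pm p)$ use $B_w=\Omega_wS$ and $\Omega_w(q\pm p,\mp p)=-\Omega_w(q,\pm p)-E_w$. This gives \eqref{star}.

By \eqref{transport}, $S(q,p)=\kappa(q)/p+O(1)$. So $\T_w$ has at most a simple pole at $p=0$, and being even in $p$ it has none. Since $\omega_g=O(p^3)$ at $u_*$,
\[
\Omega_g(q,p)=p\,\omega_g'+\tfrac12p^2\omega_g''+O(p^3),\qquad S(q,p)S(q+p,-p)=-\f{\kappa^2}{p^2}-\f{\kappa\kappa'}p+O(1).
\]
The sum in $\T_g$ therefore tends to $-\kappa^2\omega_g''-2\kappa\kappa'\omega_g'$. Applying \eqref{transport} twice gives $T_g(0,0,q)=\d_u^2\omega_g=(\d_u\kappa)\omega_g'+\kappa(\kappa\omega_g')'$. This proves \eqref{T0}.

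If $m=1$, then $E_f=\mu(0)p^2+O(p^4)$ with $\mu(0)$ invertible, $b_f=O(p^2)$ and $E_g=O(p^4)$. By \eqref{quad}, $b_g=b_fE_g/E_f=O(p^4)$. The coefficient of $p^2$ in \eqref{star} gives $\d_u\kappa-\kappa\kappa'=-\chi\kappa$, which is \eqref{visc}.
\end{proof}

\subsection{The scalar case}

Put $J_1=\{1,2\}$ and $J_2=\{2,4,6,\dots\}$.

\begin{proposition}\label{scalar}
Let $C$ be a cocycle with no terms of degree less than $2$. If $C_1$ contains no monomial $u^au_{k+1}$ with $k\in J_m$, then $C$ is trivial.
\end{proposition}

Rescaling $x$, we take $c=1$. Two remarks will be used repeatedly. First, if $C=[K,Y]$ has no terms of degree one, then $Y\in\m$, because $[uu_x,y(u)]=yu_x$.

Second, let $N\ge2$ be the least length occurring in a cocycle. Then $\Omega_jC^{(N)}_k=\Omega_kC_j^{(N)}$, so
\beq\label{R}
C_k^{(N)}=\Omega_kR,\qquad R=C_1^{(N)}/\Omega_1,\qquad \Omega_k=\gamma_k\Big(P^{km+1}-\sum_ap_a^{km+1}\Big).
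\eeq
If $R$ is a polynomial, subtracting $[K,R]$ raises $N$. The denominator of $R$ divides every $\Omega_k$. For $m=1$, a common zero of the $\Omega_k$ has at most one non-zero $p_a$. For $m=2$, at a common zero all odd power sums of $(-P,p_1,\dots,p_N)$ vanish, so these numbers are symmetric about $0$. Thus the common zeros have dimension $1$ and $\lfloor(N+1)/2\rfloor$ respectively, hence codimension at least two when $N\ge m+2$. Since $C_1$ has bounded length, we conclude:
\beq\label{long}
\text{a cocycle with no terms of length less than $m+2$ is trivial.}
\eeq

\subsubsection{The case $m=1$}
For $K+\delta C$ write $\mu=2+\delta\nu$. The hypothesis gives $\nu=O(p^2)$. Setting $p=0$ in \eqref{visc} gives $\chi=0$. Then $\d_p\nu=2\d_u\nu$, so $\nu=0$. By \eqref{transport}, all $C_k$ lie in $\m^2$. Hence $C_1^{(2)}$ is divisible by $\Omega_1=2p_1p_2$. We remove the quadratic terms by \eqref{R} and apply \eqref{long}. \qed

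\subsubsection{The case $m=2$}

\noindent{\bf Step 1: the quasilinear terms.} Apply \eqref{star} to $K+\delta C$ at any $u_*$. Here $E_w$ and $b_w$ are multiples of $\delta$, so the other factors can be computed for KdV:
\[
S=\f1{3p_1p_2},\quad\kappa=\f1{3q},\quad\T_f=0,\quad\d_u\omega_f=q,\quad\d_u\omega_g=\gamma_2q^5 .
\]
As $B_g$ is divisible by $p_1+p_2$, the function $\T_g$ is a homogeneous cubic polynomial. Its coefficient of $q^3$ is $7\gamma_3/9\ne0$, by \eqref{T0}. The coefficients of $q^3$ and $q^5$ in \eqref{star} give $E_f=0$ and $b_f=0$.

The first equality says that $\omega_f$ is odd in $p$. With the hypothesis it gives $C_1\in\m^2$, and then $C_k\in\m^2$ for all $k$ by \eqref{transport}. The second shows that, for every cocycle in $\m^2$,
\beq\label{bf}
p_1+p_2\ \text{divides}\ C_1^{(2)} .
\eeq

\medskip\noindent{\bf Step 2: Galilean invariance.} We prove that cocycles in $\m^2$ are trivial by induction on the weight $s\in\mathbb Z$. For $s$ very negative $C_1=0$, and then $C=0$ by \eqref{R}. In general $C'_k=\d_uC_k-C_{k-1}$, with $C_{-1}=0$, is a cocycle in $\m^2$ of weight $s-2$. So $C'=[K,Y']$ with $Y'\in\m$. Choose $Y\in\m$ of weight $s$ with $\d_uY=Y'$. Then $[K_k,Y]\in\m^2$, because scalar Miura matrices commute. Subtracting $[K,Y]$, we may assume $\d_uC_k=C_{k-1}$.

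Now $C_0$ commutes with $K_1$, so it vanishes. Hence $C_1$ does not contain the undifferentiated $u$, that is, its symbols are divisible by every $p_a$.

\medskip\noindent{\bf Step 3: length two.} Here $\Omega_1=3p_1p_2(p_1+p_2)$. By \eqref{bf}, $R=C^{(2)}_1/\Omega_1$ is a polynomial of degree $s-2$, and it is zero if $s<2$. For $s\ge2$ the trivial cocycle $[K,u_s]$ has
\[
R=-\f{(p_1+p_2)^s-p_1^s-p_2^s}{3p_1p_2},\qquad R(p,0)=-\f s3p^{s-2}.
\]
Subtracting a multiple of it, we make $R$ divisible by $p_1p_2$. We then subtract $[K,R]$. Neither $u_s$ nor $R$ contains $u$, so $C_1$ still does not contain $u$. Now $C$ starts at length three.

\medskip\noindent{\bf Step 4: length three.} Let $R=C_1^{(3)}/\Omega_1$, where $\Omega_1=3(p_1+p_2)(p_1+p_3)(p_2+p_3)$. It vanishes when any $p_a$ does. Its residue on $p_1+p_2=0$ is
\[
\Xi(p,q)=\f{C_1^{(3)}(p,-p,q)}{3(q^2-p^2)} .
\]
The numerator is homogeneous, even in $p$ and divisible by $p^2q$. By symmetry and \eqref{long}, it suffices to show that $\Xi=0$.

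The bracket and the Jacobi identity extend to rational symbols, so $C-[K,R]$ is a cocycle starting at length four. Its part of that length is $\Omega_kR_4$ for some rational $R_4$. For $k=1$,
\beq\label{R4}
\Omega_1R_4=C_1^{(4)}-P\sum_{a<b<c}R(p_a,p_b,p_c)+\sum_{a<b}(p_a+p_b)R(p_a+p_b,p_c,p_d),
\eeq
where $\{c,d\}$ is the complement of $\{a,b\}$ in the last sum. For every $k$, the poles of $\Omega_kR_4$ are simple and lie on the hyperplanes $p_a+p_b=0$ and $p_a+p_b+p_c=0$. The $\Omega_k$ are coprime, so the same is true of $R_4$. The right side of \eqref{R4} vanishes on $p_4=0$, while $\Omega_1$ does not. Near a generic point $(p,-p,q,0)$ we therefore have
\[
R_4=\f{p_4\,\Gamma}{(p_1+p_2)(p_1+p_2+p_4)}
\]
with $\Gamma$ regular. Hence the residues on the two polar hyperplanes have opposite limits at that point. By \eqref{R4}, with $p_1=p$ and $p_3=q$, these residues are
\[
\f{\Xi(p,q+p_4)-\Xi(p,q)-\Xi(p,p_4)}{3qp_4}\qquad\text{and}\qquad\f{\sum_{a=1,2,4}p_a\Xi(p_a,q)}{3p_1p_2p_4}.
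\]
Letting $p_4\to0$ and using $\Xi(0,q)=\Xi(p,0)=0$, we get
\beq\label{pde}
\f{\d_q\Xi(p,q)-\d_q\Xi(p,0)}q+\f{\d_p(p\,\Xi(p,q))}{p^2}=0 .
\eeq
Suppose $\Xi\ne0$, and let $p^aq^b$ be the monomial of $(q^2-p^2)\Xi$ with least $a$, normalized to have coefficient one. Expand \eqref{pde} in $p$. The coefficient of $p^{a-2}q^{b-2}$ is $a+1$ if $b>1$, and $a+2$ if $b=1$. This is a contradiction, and Proposition \ref{scalar} is proved. \qed

\subsection{The case of $n$ components}

Let $K_{i,k}$ be the field whose only component is the $i$-th, equal to $K_k$ in the variable $u^i$ with $m=m_i$ and some $c\ne0$. Give $u^i_k$ the weight $m_i+k$. Cocycles $(C_{l,k})$ are defined as before. We call $Y$ \emph{diagonal} if $Y\in\m^n$ and its Miura matrix is diagonal.

\begin{proposition}\label{product}
Let $C$ be a cocycle of weight $s$ consisting of diagonal fields. Assume that, for all $i$:
\begin{enumerate}
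\item[(i)] no $\pi_iC^i_{l,k}$ has terms of degree one;
\item[(ii)] $C^i_{i,1}$ contains no monomial $(u^i)^au^i_{k+1}$ with $k\in J_{m_i}$;
\item[(iii)] for $l\ne i$, $C^i_{l,0}$ contains no monomial $(u^i)^a(u^l)^bu^i_1$, where $b\ge1$ if $m_l=2$, and $b=1$ if $m_l=1$.
\end{enumerate}
Then $C=[K,Y]$ with $Y$ diagonal of weight $s$.
\end{proposition}
\begin{proof}
Fix $i$. The $i$-th component of $[K_{l,k},Y]$ involves only $Y^i$. Let $\mathcal P_l$ be the polynomials in the jets of $u^l$, and $\mathcal P^+_l$ those without constant term. The space of $i$-th components is the direct sum of the invariant subspaces
\[
V_A=\mathcal P_i\otimes\bigotimes_{l\in A}\mathcal P_l^+,\qquad i\notin A,
\]
and we treat each separately.

Let $A=\emptyset$. For $l\ne i$, $C_{l,k}$ commutes with $K_{i,1}$, so it vanishes by (i) and Lemma \ref{centr}. Proposition \ref{scalar} applies to the $C_{i,k}$, and gives $Y^i\in\m$.

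Let $l\in A$. Then $K_{l,0}$ acts as $-\d^{(l)}$, where $\d^{(l)}$ is the total derivative of the factor $\mathcal P_l^+$. This operator is injective. If $C_{l,0}=-\d^{(l)}Y^i$, the cocycle identity therefore gives $C=[K,Y]$ on $V_A$. So we must show that the class of $C_{l,0}$ in $V_A/\d^{(l)}V_A$ is zero. By the cocycle identity this class is annihilated by every $K_{j,k}$.

If $A$ contains $j\ne l$, then $\d^{(j)}$ is injective on the quotient, and the class vanishes. If $A=\{l\}$, then $K_{i,1}$ acts only on the first factor of $\mathcal P_i\otimes(\mathcal P_l^+/\d_x\mathcal P_l^+)$, and $K_{l,1}$ only on the second. So the class lies in
\[
\{\text{symmetries of }K_{i,1}\}\otimes\{\text{conserved functionals of }K_{l,1}\}.
\]
A symmetry has no term of degree zero. By Lemma \ref{centr}, it is determined by its term $y(u^i)u^i_1$, and a conserved functional is determined by its term $\int\rho(u^l)dx$. For Burgers, conservation in degree two gives $\int\rho''u_x^2dx=0$, so $\rho$ is linear. Hence the class vanishes by (iii).

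Finally, $\d^{(j)}Y^i=-C^i_{j,0}$ for all $j\in A$. Modulo $\m^2$ the right side contains no derivative of $u^j$. So this part of $Y^i$ has no term of degree zero and no term $y(u)u^j_k$. Thus $Y$ is diagonal.
\end{proof}

\section{Completeness of the Miura invariants}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmB}(b)]
Let $X$ and $\tilde X$ have the same $m_i$ and the same data, and diagonal Miura matrices. Expand them at the origin and use the weights above, with $c=c_{i,m_i}(0)$ in $K_{i,k}$. The \emph{leading part} of a field is its part of lowest weight. Leading parts of commuting fields commute.

\medskip\noindent{\bf Step 1: the leading part of $X_{l,k}$ is $K_{l,k}$.} A field in $\m^2$ has weight at least $2+2-2=2$. So the leading part of $X_{l,0}$ is $K_{l,0}$, of weight one. The leading part $Z$ of any flow commutes with all the $K_{l,0}$, and hence $Z^i=\pi_iZ^i$.

Now $\pi_lX^l_{l,1}$ is $K_{l,1}$ plus terms of higher weight. For $i\ne l$, $\pi_iX^i_{l,1}$ lies in $\m^2$ by \eqref{transport}, so its weight as a field is at least $m_i+2\ge m_l+1$. Therefore the $l$-th component of the leading part of $X_{l,1}$ is $K_{l,1}$.

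It follows that each $Z^i$ is a scalar symmetry of $K_{i,1}$. Such a symmetry is determined by its linear terms, because $\Omega_1\ne0$ in lengths $N\ge2$. The claim now follows from \eqref{lin}, which also holds for the $K_{l,k}$.

\medskip\noindent{\bf Step 2: formal equivalence.} Suppose that, for all $l$ and $k$, $X_{l,k}-\tilde X_{l,k}$ has weight at least $km_l+1+s$. This holds for $s=1$. The parts $C_{l,k}$ of exactly that weight form a cocycle of diagonal fields.

Condition (i) of Proposition \ref{product} holds because $w_{l,k}$ and $\tilde w_{l,k}$ have the same axis data. Condition (ii) holds because the Miura data agree. For (iii), take $w=w_{l,0}$, so that $a_{il}=\d_lw^i/(w^l-w^i)$ with denominator $1$ at the origin. The difference $w-\tilde w$ has weight at least $s$; let $\Delta$ be its part of weight $s$. Then $\d_l\Delta^i$ is the part of weight $s-m_l$ of $a_{il}-\tilde a_{il}$. It therefore vanishes on the plane or axis listed in Table \ref{tab}, which is (iii).

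Hence $C=[K,Y_s]$ with $Y_s$ diagonal. Subtracting multiples of the $K_{i,k}$, we arrange that $Y^i_s$ contains no monomial $(u^i)^ku^i_1$. The Miura transformation generated by $Y_s$ replaces $\tilde X$ by $\tilde X+[\tilde X,Y_s]+\dots$. It preserves the Miura matrices and raises $s$ by one. The composition of these transformations converges in the weight filtration. Its limit is a Miura transformation $\Phi$ with coefficients in $\C[[u]]$ that takes each $\tilde X_{l,k}$ to $X_{l,k}$. In particular $a_{ij}=\tilde a_{ij}$.

\medskip\noindent{\bf Step 3: $\Phi$ is holomorphic on $U$.} Let $Y$ be its term of degree $d$, and assume that the lower terms are holomorphic. Then $[X^0_w,Y]$ is holomorphic on $U$ for every $w$ in the span of the $w_{l,k}$.

For $d=1$ we have $Y^i=y^iu^i_1$, where $y$ has zero axis data, and
\[
[X^0_w,Y]^i=-\sum_{j\ne i}(w^j-w^i)\,b_{ij}\,u^i_1u^j_1,\qquad b_{ij}=\d_jy^i-a_{ij}(y^j-y^i).
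\]
As $w$ varies, the functions $w^j-w^i$ have no common zero. So $b_{ij}$ is holomorphic, and Lemma \ref{goursat} applies.

For $d\ge2$, Lemma \ref{alg} at the origin and Cramer's rule show that $Y$ is meromorphic on $U$. The same lemma at any other point shows that $Y$ is holomorphic there.

Finally, for an arbitrary $w$, the transform of $\tilde X_w$ differs from $X_w$ by a field of degree at least two commuting with all $X_{l,k}$. This field is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Necessity is the theorem of \cite{AL}. Conversely, suppose the invariants coincide. Since $\lambda_i=\omega^i_v/p$ depends on $p$, the left side of \eqref{transport} for $w=v$ is non-zero. So $\lambda_i$ determines $\mu_i$, and $\mu_i\ne0$. Move the origin to a point where every $\mu_i(0,p)$ is non-zero. By \eqref{transport}, the two deformations are non-degenerate and have the same $c_{i,k}$. They have the same $a_{ij}$, so Theorem \ref{thmB}(b) applies.
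\end{proof}

\section{Deformations to all orders in $\epsilon$}\label{sec5}

\subsection{The general strategy}

We start from $n$ decoupled scalar deformations. For $f=(f_1,\dots,f_n)$, with $f_i$ holomorphic on $U_i$, let $D_f$ be the derivation of the corresponding flow. A \emph{conservation law} is a continuous linear map $f\mapsto h(f)\in\A$ with $D_fh(f')=D_{f'}h(f)$. Any such map with values in $\C$ is an example.

A scalar conserved density $\rho_g=\int_0^ug(s)ds+\dots$ gives the conservation law
\[
h_g(f)=\d_x^{-1}D_f\rho_g=\int_0^ug(s)f(s)\,ds+\dots .
\]
Its terms of positive degree are differential expressions in $f$. Indeed, on such terms $\d_x$ is the sum of an injective algebraic operator and of $u_1\d_u$, which raises the number of derivative factors. So it has a left inverse which is a differential operator in $u$.

We say that a scalar deformation \emph{has all conservation laws} if $\rho_g$ exists for every $g$ and can be chosen holomorphic in any parameter on which $g$ depends holomorphically. For Burgers and KdV the flows with arbitrary $f$ are
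\beq\label{gal}
K_f=\sum_{j\ge0}f^{(j)}(u)\,K_j|_{u=0},
\eeq
by the Galilean relation. KdV has all conservation laws, with $\rho_g=\d_x^{-1}K_g$. Burgers has $\rho_1=u$.

Let $\mathcal F$ be the space of tuples $F=(F_i(z))$, where $F_i(z)\in\A$ depends holomorphically on $z\in U_i$. Extend $f\mapsto D_f$ and the conservation laws $\A$-linearly to $\mathcal F$. This means that they act in the variable $z$, with the jets in $F$ treated as parameters. Derivations of $\A$ act on $\mathcal F$ with $z$ fixed.

\begin{lemma}\label{recip}
Let $\Theta:\mathcal F\to\mathcal F$ be $\A$-linear, with each $f\mapsto(\Theta f)_i(z)$ a conservation law. Assume that its part $\Theta_0$ of degree zero is invertible. Put $E=\Theta_0^{-1}(1,\dots,1)$, and assume that $\eta_i=E_i|_{z=u^i}$ has no zeros.

Then the derivations $D'_f=D_{\Theta^{-1}f}$ commute, and they are evolutionary with respect to $\d'_x=D'_{(1,\dots,1)}$. Their Miura matrices are diagonal. With $F=\Theta_0^{-1}f$, their velocities and dispersion relations satisfy
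\beq\label{newomega}
w^i=F_i|_{z=u^i}/\eta_i,\qquad \omega'^{\,i}_f\big(u,\omega^i_E(u,p)\big)=\omega^i_F(u,p).
\eeq
If $h$ is a conservation law, then $h\circ\Theta^{-1}$ is one for the new flows.
\end{lemma}
\begin{proof}
For $G,G'\in\mathcal F$ put $Z=D_GG'-D_{G'}G$. Then
\[
[D_G,D_{G'}]=D_Z,\qquad D_Gh(G')-D_{G'}h(G)=h(Z).
\]
This follows from the Leibniz rule when $G$ and $G'$ are polynomial in $z$, and by continuity in general. Take $G=\Theta^{-1}f$, $G'=\Theta^{-1}f'$ and $h=\Theta$. The second identity gives $\Theta Z=0$, so $Z=0$. This proves commutativity and the last claim.

The part of lowest degree of $(\d_x')^ku^i$ is $\eta_i^ku^i_k$ plus a polynomial in lower derivatives. So these elements are new jet coordinates on $\A$, and the $D'_f$, which commute with $\d_x'$, are evolutionary in them. On $\m/\m^2$, with $u^i_k$ identified with $p^k$, $D'_f$ multiplies the $i$-th summand by $\omega^i_F$. This gives \eqref{newomega}.
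\end{proof}

We apply the lemma first to produce the Miura data, and then to couple the components.

\subsection{The scalar case}

\begin{proposition}\label{exist1}
Let $m\in\{1,2\}$, and let $c_k$, $k\in J_m$, be holomorphic on a disc on which $c_m$ has no zeros. There is a scalar integrable deformation of type $m$ on this disc with these data. For $m=2$ it is even in $\epsilon$ and has all conservation laws. For $m=1$ it has a conserved density $\rho_g$ with $g(0)=1$.
\end{proposition}
\begin{proof}
Start from $K_f$ with $c=1$. Let $g_k(z,s)=(z-s)^{k-1}/(k-1)!$ and
\[
(\Theta f)(z)=\theta_0(z)f(z)+\sum_{k=1}^N\theta_k(z)\Big(\int_0^zg_k(z,s)f(s)\,ds-h_{g_k(z,\cdot)}(f)\Big).
\]
For Burgers we take $N=1$, so that only $\rho_1$ is used. We have $\Theta_0=\sum_k\theta_k(z)\big(\int_u^z\big)^k$. This is a Volterra operator, invertible if $\theta_0$ has no zeros, and \eqref{newomega} gives $w=f(u)$.

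Fix $u$, and let $E_j$ and $F_j$ be the $j$-th derivatives at $z=u$ of $\Theta_0^{-1}1$ and $\Theta_0^{-1}(z-u)$. Then $F_0=0$ and $E_0=F_1=1/\theta_0$. For $k\ge1$, both $E_k$ and $F_{k+1}$ equal $-\theta_k/\theta_0^2$ plus differential expressions in $\theta_0,\dots,\theta_{k-1}$. By \eqref{newomega} the new invariants are given by
\[
p'=\sum_{j\ge0}E_j\gamma_jp^{jm+1},\qquad\sum_{k\ge1}c_k\,p'^{\,k+1}=\sum_{j\ge1}F_j\gamma_jp^{jm+1}.
\]
Since $(m+1)\gamma_k-\gamma_{k+1}=(k+1)m\gamma_{k+1}$, we find
\[
c_m=\theta_0^m,\qquad c_{(k+1)m}=(k+1)m\,\gamma_{k+1}\,\theta_0^{(k+1)m-1}\,\theta_k+(\text{terms in }\theta_0,\dots,\theta_{k-1}).
\]
These equations can be solved successively for the $\theta_k$ on the whole disc. The new density $h_g(\Theta^{-1}1)$ has a leading term with derivative
\[
\f{g(u)}{\theta_0(u)}+\int_0^ug(s)\,\d_uE(u;s)\,ds .
\]
For $m=1$ we take $g$ constant, and the proof is complete. For $m=2$ this is an invertible Volterra transform of $g$. So for each $N$ the new hierarchy has all conservation laws. It is even by construction.

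It remains to let $N\to\infty$. In the part of $\Theta$ of degree $d$, the term containing $\theta_k$ is divisible by $(z-u)^{k-M_d}$, with $M_d$ independent of $k$. Each homogeneous part of the new flows involves only finitely many Taylor coefficients at $z=u$, so it is independent of $N$ for large $N$. By Lemma \ref{centr}, the same holds for the variational derivative of the conserved density with a given leading term. The densities of the limit are recovered from $\rho=\int_0^1u\,\f{\delta\rho}{\delta u}[tu]\,dt$.
\end{proof}

\subsection{The case of $n$ components}

\begin{proof}[Proof of Theorem \ref{thmB}(c) and (d)]
Take the $n$ scalar deformations of Proposition \ref{exist1} with the given Miura data. Let $h^{(l)}_g$ be the conservation laws of the $l$-th one, and put
\beq\label{glue}
(\Theta f)_i(z)=f_i(z)-\sum_{l\ne i}h^{(l)}_{r_{il}(z,\cdot)}(f_l).
\eeq
If $m_l=2$, the kernel $r_{il}(z,s)$ is arbitrary. If $m_l=1$, we take $r_{il}=\hat r_{il}(z)g_l(s)$, where $\rho_{g_l}$ is the available density and $g_l(0)=1$.

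Work on discs of radius $\varrho$ centred at $0$, with $r$ in a fixed ball for the supremum norm. Then $\Theta_0=1+O(\varrho)$, and Lemma \ref{recip} applies for small $\varrho$.

The sum in \eqref{glue} lies in the ideal $\ker\pi_i$, and all the $D_G$ preserve this ideal. Hence
\beq\label{axis}
\pi_i(\Theta^{-1}f)_i=f_i,\qquad \pi_iD'_f=D_{f_i}\pi_i .
\eeq
So the new flow $D'_f$ has axis data $f$, and the $c_{i,k}$ are those of the scalar factors.

Differentiate $\Theta_0F=f$ in $u^l$. For $l\ne i$, the functions $\psi_i=F_i|_{z=u^i}$ satisfy $\d_l\psi_i=\beta_{il}\psi_l$, where
\[
\beta_{il}=(\Theta_0^{-1}r_l)_i|_{z=u^i},\qquad r_l=(r_{jl}(z,u^l))_j,\quad r_{ll}=0 .
\]
Therefore $w^i=\psi_i/\eta_i$ satisfies \eqref{tsarev} with $a_{il}=\beta_{il}\eta_l/\eta_i$. This system is compatible, since it has solutions with arbitrary axis data.

By the Neumann series, $a_{il}-r_{il}(u^i,u^l)$ is $O(\varrho)$ and has Lipschitz constant $O(\varrho)$ as a function of $r$. So the map from the unknowns $r_{il}$ and $\hat r_{il}$ to the dispersionless data of Table \ref{tab} is the identity plus a small contraction. For small $\varrho$ it attains the prescribed data. This proves (c).

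Now let all $m_i=2$. By \eqref{darboux}, the Taylor series of the $a_{il}$ are determined by their restrictions to the $(u^i,u^l)$-planes. Hence every semi-Hamiltonian hierarchy is obtained, with arbitrary Miura data, and (b) gives the classification. The construction is even in $\epsilon$.

A hydrodynamic conserved density satisfies $\d_i\d_j\rho=a_{ij}\d_i\rho+a_{ji}\d_j\rho$, so it is determined by its restrictions to the axes. By \eqref{axis}, the leading term of the conserved density $\sum_lh^{(l)}_{g_l}\big((\Theta^{-1}(1,\dots,1))_l\big)$ restricts on the $l$-th axis to $\int_0^{u^l}g_l$, and the $g_l$ are arbitrary. This proves (d).
\end{proof}

\subsection{Conservation laws and flat $F$-manifolds}

A scalar conservation law $u_t=\d_x(u^2/2+\dots)$ has a unique \emph{normal form} under the transformations $u\mapsto u+\d_x(\dots)$. In it, the terms of the flux of degree at least two do not contain $u_x$ \cite{ALM1,ALM2}.

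\begin{corollary}[The Arsie--Lorenzoni--Moro conjectures]
Consider an integrable normal form with Miura invariant $u+\sum c_k(u)p^k$.
\begin{enumerate}
\item If $c_1\equiv0$ and $c_2\not\equiv0$, it is even in $\epsilon$ and is determined by $c_2,c_4,\dots$. These functions can be prescribed arbitrarily on any disc where $c_2$ has no zeros.
\item If $c_1\not\equiv0$, it is determined by $c_1$. This function can be prescribed arbitrarily on any disc where it has no zeros.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{centr}, a Miura transformation between two such conservation laws has the form $u\mapsto u+\d_x(\dots)$. Conversely, a conserved density $u+\dots$ can be taken as the new dependent variable. So the first claim follows from Theorem \ref{thmB}(b), Proposition \ref{exist1} and the uniqueness of the normal form, applied near a point where $c_2\ne0$.

For the second, write a viscous flow as $uu_x+c_1u_{xx}+e\,u_x^2+\dots$. Then $\chi=(c_1'-e)/c_1$, and \eqref{visc} at $p=0$ reads $c_2=2c_1c_1'-\f43\chi c_1^2$. A conservation law has $\chi=0$, so $c_1$ determines $c_2$, and uniqueness follows. Conversely, prescribe $c_2=2c_1c_1'$, so that $e=c_1'$. The density $\rho_g$ of Proposition \ref{exist1} satisfies $(gc_1)'=ge$, hence $g=1$.
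\end{proof}

\begin{remark}
In canonical coordinates, the principal hierarchy of a semisimple flat $F$-manifold consists of flows $X^0_w$ \cite{LPR}, and the flat coordinates are conserved densities. So Theorem \ref{thmB}(d) gives its deformations as systems of conservation laws. For $B_2$ and $I_2(m)$, the deformations of \cite{AL} with no first order term depend at order $\epsilon^2$ on two functions, which are read off from $c_{1,2}$ and $c_{2,2}$. Near any point where both are non-zero, these deformations therefore extend to all orders.
\end{remark}

\section{The degenerate case}\label{sec6}

Outside the class of conservation laws there is an elementary counterexample. The flows $u_t=f(u+\epsilon u_x)u_x$ commute and have invariant $f(u)$. The term $\epsilon f'(u)u_x^2$ cannot be removed, since scalar fields of degree one commute. A Hamiltonian example requires more work. We use canonical transformations with poles at $u_x=0$, and show that the poles in the Hamiltonians can be cancelled order by order.

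\subsection{Residues at a critical point}

Let $\mathcal B=\C[u,u_1^{\pm1},u_2,u_3,\dots]$. In this section $u_k$ has weight $3-k$. The Poisson bracket of $\d_x$ is defined on $\mathcal B/\d_x\mathcal B$.

For $h\in\mathcal B$, substitute $u(x)=u+u_2x^2/2+u_3x^3/6+\dots$, and let $\res h$ be the coefficient of $x^{-1}$. It lies in $\mathcal R[u]$, where $\mathcal R=\C[u_2^{\pm1},u_3,\dots]$. The residue commutes with $\d_u$, and it vanishes on polynomials and on total derivatives.

\begin{lemma}\label{poly}
Suppose that every monomial of $h\in\mathcal B$ is a power of $u$ times a monomial in $u_1^{\pm1},u_2,\dots$ of non-negative weight. If $\res h=0$, then $h$ is a polynomial modulo $\d_x\mathcal B$.
\end{lemma}
\begin{proof}
In such a monomial $u^au_1^{-j}u_2^bM(u_3,\dots)$ we have $b\ge2j$. If $j\ge2$, subtract the total derivative of $u^au_1^{1-j}u_2^{b-1}M/(1-j)$. This lowers the order of the pole and preserves the hypothesis. We are left with a polynomial plus $A/u_1$, where $A$ does not contain $u_1$. Its residue is $A/u_2$.
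\end{proof}

For $k\ge1$ let $D_k=D_{u^ku_1/k!}$. The variation $u(x)^ku'(x)/k!$ preserves the conditions $u(0)=u'(0)=0$. It therefore defines a derivation $\Lambda_k$ of $\mathcal R$, of degree $1$ and weight $3k-1$, with
\beq\label{equiv}
\res(D_kh)|_{u=0}=\Lambda_k\big(\res h|_{u=0}\big).
\eeq

\begin{lemma}\label{poincare}
Let $r_k\in\mathcal R$, $k\ge1$, vanish for large $k$ and satisfy $\Lambda_jr_k=\Lambda_kr_j$. Then there is $V\in\mathcal R$ with $r_k=\Lambda_kV$ for all $k$.
\end{lemma}
\begin{proof}
Write $u(x)=u_2\zeta^2/2$ and $x=\zeta+\sum_{j\ge2}\xi_j\zeta^j$. Then $\xi_j$ is $-u_{j+1}/((j+1)!\,u_2)$ plus a polynomial in $u_2^{\pm1},\dots,u_j$. So $\mathcal R=\C[u_2^{\pm1},\xi_2,\xi_3,\dots]$. At fixed $u$, the variation changes $x$ by $-u^k/k!$. Hence
\[
\Lambda_k=-\f{(u_2/2)^k}{k!}\,\f\d{\d\xi_{2k}},
\]
and the claim is the polynomial Poincar\'e lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

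\noindent{\bf Step 1: the transformations.} Let $W\in\mathcal B$ have weight $7$ and positive degree, and not contain $u$. Then $Q=\d_x\f{\delta W}{\delta u}$ has weight $3$ and does not contain $u$. The automorphism $\exp D_Q$ preserves the weight and the Poisson bracket, and it commutes with $\d_u$. Any composition of such automorphisms takes the functionals $\int u^{k+2}dx/(k+2)!$ to commuting functionals
\[
H_k=\int\f{(u+Z)^{k+2}}{(k+2)!}\,dx,
\]
where $Z$ has weight $3$ and does not contain $u$. We have $H_0=\int u^2dx/2$ and $\d_uH_{k+1}=H_k$, and the densities satisfy the hypothesis of Lemma \ref{poly}.

Let $r_k\in\mathcal R$ be the residue at $u=0$ of the part of $H_k$ of a given degree $d$. If all $r_k$ vanish, then so do the full residues, by induction on $k$. In that case all the $H_k$ have polynomial densities in degree $d$.

If $W$ has degree $d-1$, applying $\exp D_Q$ changes nothing below degree $d$. In degree $d$ it adds $-\int D_kW\,dx$ to $H_k$.

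\medskip\noindent{\bf Step 2: the first term.} Take $W=-\f1{25}u_2^9/u_1$. Its residue $-u_2^8/25$ is annihilated by every $\Lambda_k$. By \eqref{equiv}, the $H_k$ are polynomial in degree $18$. Moreover $D_1W=\d_x(uW)+25u_1W$, so the term of $H_1$ in this degree is $\int u_2^9dx$.

\medskip\noindent{\bf Step 3: the induction.} Suppose the $H_k$ are polynomial in degrees less than $d$, where $d>18$. The residue $r_k$ in degree $d$ has degree $d-1$ and weight $3k+7$. A monomial of $\mathcal R$ has degree at least twice its weight, so $r_k=0$ for large $k$.

Take the residue of $\{H_j,H_k\}=0$ in degree $d+1$. Brackets of polynomial terms do not contribute, so \eqref{equiv} gives $\Lambda_jr_k=\Lambda_kr_j$. By Lemma \ref{poincare}, $r_k=\Lambda_kV$, and we may take $V$ homogeneous of degree $d-2$ and weight $8$. The only variable of $\mathcal R$ with positive weight is $u_2$. Hence \emph{$V$ contains no negative power of $u_2$}.

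Therefore $W=Vu_2/u_1$ belongs to $\mathcal B$. It has weight $7$, degree $d-1$ and residue $V$. The corresponding automorphism makes all the $r_k$ vanish. Only degrees divisible by $18$ occur, and in the limit we obtain the functionals of Theorem \ref{thmC}(a).

\medskip\noindent{\bf Step 4: the invariant and non-triviality.} The polynomial $\d_x\f{\delta H_1}{\delta u}$ has weight $5$ in each degree. Its terms of order $\epsilon^d$, $d>0$, do not contain $u$ and have $2+d/3$ factors. So its Miura invariant is $u$.

The flows $\d_x\f{\delta H_k}{\delta u}$ satisfy the Galilean relation. At $u=0$ their terms have weight $3k+2$, hence degree at least $(3k+2)/2$. So \eqref{gal} extends them to an integrable deformation $X_f$. It has all conservation laws, with $\rho_g=\d_x^{-1}X_g$, because $\int\f{\delta H_{k+1}}{\delta u}dx=H_k$.

Suppose a Miura transformation takes $uu_x$ to the flow of $H_1$. Composing with the exponential of a symmetry $y(u)u_x$, we remove its term of degree one. Its terms of degree $2,\dots,17$ then vanish by Lemma \ref{centr}. Its term of degree $18$ gives a polynomial $Y$ with
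\beq\label{contra}
[uu_x,Y]|_{u=0}=[uu_x,Q],\qquad Q=\d_x\f{\delta}{\delta u}\f{u_2^9}{u_1}.
\eeq
This says $(L-u_1)(Y|_{u=0}-Q)=0$, so $Y|_{u=0}=Q$ by \eqref{Linj}. But the coefficient of $u_5$ in $Q$ is $72u_2^7/u_1$, which is not a polynomial. This proves (a).

\medskip\noindent{\bf Step 5: systems.} We may assume $1\in I$. Apply the construction \eqref{glue}, with the kernels that produce the given hierarchy, to the undeformed flows $f(u)u_x$ for $i\in I$ and to KdV for $i\notin I$. Apply it again with the first factor replaced by the deformation of part (a). All these factors have all conservation laws, so the hydrodynamic densities extend. By \eqref{newomega} and \eqref{axis}, the two results have the same Miura invariants, of the stated form. They agree below order $\epsilon^{18}$.

Suppose they are Miura equivalent. The term of degree one of the transformation commutes with all $X^0_w$, so it equals some $X^0_y$. We remove it by composing with the exponential of $X_y$. The terms of degree $2,\dots,17$ then vanish by Lemma \ref{alg}. In the equation for the term of degree $18$, take the flow $w_{1,1}$, apply $\pi_1$ to the first component and set $u=0$. Since $\d_jw^1_{1,1}(0)=0$ for $j\ne1$, \eqref{axis} gives a polynomial solution of \eqref{contra}, which is impossible. \qed

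\begin{remark}
The conjecture of Dubrovin, Liu, Yang and Zhang \cite[Conjecture 6.1]{DLYZ} is restated as \cite[Conjecture 3.7]{BR}. Its second part asserts that a tau-symmetric deformation whose standard form $\int(u^3/6+a\epsilon^2u_x^2+\dots)dx$ has $a=0$ is trivial. The hierarchy of Theorem \ref{thmC}(a) is tau-symmetric, with densities $\delta H_{k+1}/\delta u$, because $\d_uH_1=H_0$ \cite[Remark 3.3]{BR}. It has $a=0$, since $-2a$ is the Miura coefficient $c_2$. It is not trivial, so that assertion is false. The low order verification in \cite{DLYZ} stopped before order $\epsilon^{18}$.
\end{remark}

\section{Conclusions}

If each Miura invariant depends on $p$, the invariants are complete. Near a generic point, the system then arises from copies of the Burgers and KdV hierarchies by reciprocal and Miura transformations, and its free parameters are those of Table \ref{tab}. No Hamiltonian structure is needed. If some invariant does not depend on $p$, there are inequivalent deformations which the linearization at constant solutions cannot distinguish.

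The following questions are not settled here.
\begin{itemize}
\item The classification of the degenerate deformations. Section \ref{sec6} suggests that their invariants are attached to the critical points of $u(x)$.
\item The conditions on the data under which a deformation extends holomorphically across the zeros of $c_{i,m_i}$.
\item The choices of data for which the series in $\epsilon$ truncate or converge.
\end{itemize}

\end{document}
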